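\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{eg}[thm]{Example}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\newtheorem*{claim*}{Claim}
\newcommand{\C}{\mathbb{C}_\infty}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Zt}{\widetilde{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\tr}{\mathrm{tr}}

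\title[Zilber--Pink for curves in Drinfeld modular varieties]{Standard parts and the Zilber--Pink conjecture for curves in Drinfeld modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study unlikely intersections in products of the moduli spaces of Drinfeld $\FF_q[\theta]$-modules. We prove the Zilber--Pink conjecture for Hodge generic curves defined over $\overline{\FF_q(\theta)}$, in all ranks and all characteristics, with no asymmetry or degeneration hypothesis. The main step is a height bound, obtained by taking the standard part of a sequence of Frobenius translates.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{PS}, Peterzil and Starchenko computed the $\mu$-stabilizer of an unbounded type as the standard part of a translate $X\cdot a^{-1}$, where $a$ realizes the type. This description was carried over to algebraically closed fields in \cite{KSY} and to ACVF by Ye \cite{Ye}. The mechanism is the same in each case: an object whose complexity stays bounded while it is translated indefinitely has a standard part, and the standard part has symmetries that the object did not have. A similar pattern appears in this paper, where the Frobenius of a $t$-motive does the translating, and we apply the outcome to unlikely intersections.

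Let $A=\FF_q[\theta]$, $F=\FF_q(\theta)$, and let $\C$ be the completed algebraic closure of $\FF_q((1/\theta))$. For $r\geq2$, let $M_r$ be the coarse moduli space of Drinfeld $A$-modules of rank $r$. It is affine of dimension $r-1$, and $M_2$ is the $j$-line. The special subvarieties of $M_{r_1}\times\dots\times M_{r_n}$ are obtained by imposing extra endomorphisms and isogenies (see Definition~\ref{def:special}). Those of dimension $0$ are the CM points, for which Breuer proved the following.

\begin{fact}[{\cite{Br1,Br2}}]\label{fact:breuer}
An irreducible curve in $M_r$, or in $M_2^n$ with $q$ odd, that contains infinitely many CM points is special.
\end{fact}

Hubschmid \cite{Hu} treated subvarieties of $M_r$ of any dimension when the CM fields are separable. Recently, Binyamini, Novikov and Saettone \cite{BNS1,BNS2} brought the Pila--Zannier strategy \cite{PZ} to $M_2^n$, using the counting theorem of \cite{BK}. They proved an Ax--Schanuel theorem there, with a view to going beyond Andr\'e--Oort.

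It is then natural to ask for the analogue of the Zilber--Pink conjecture \cite{Pink}, in which CM points are replaced by all special subvarieties that are too small to be expected to meet the curve. A curve is \textbf{Hodge generic} if it lies in no proper special subvariety.

\begin{thm}\label{thm:main}
Let $Z\subseteq M_{r_1}\times\dots\times M_{r_n}$ be a Hodge generic irreducible curve defined over $\Fb$. Then only finitely many points of $Z$ lie on special subvarieties of codimension at least $2$.
\end{thm}

For $n=1$, this says that in a non-isotrivial one-parameter family of rank $r\geq 3$ with generic endomorphism ring $A$, only finitely many members have an extra endomorphism. For $M_2^n$, it is the analogue of the Zilber--Pink conjecture for curves in $Y(1)^n$. Over $\overline{\mathbb Q}$, Habegger and Pila \cite{HP} proved that conjecture for asymmetric curves, and Daw and Orr \cite{DO} proved it for curves through $(\infty,\dots,\infty)$. In both papers the hypothesis is used to bound heights. We obtain such a bound for every Hodge generic curve. Below, $h$ is a logarithmic Weil height and $\deg_\tau f=\log_q\deg f$.

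\begin{thm}\label{thm:height}
Let $Z$ be as above. There is a constant $c$ with the following property. Let $x=(\varphi_1,\dots,\varphi_n)\in Z(\Fb)$, and let $f:\varphi_i\to\varphi_j$ be an isogeny, with $f\notin A$ if $i=j$. Then $h(x)\leq c(1+\deg_\tau f)$.
\end{thm}

In $M_2^2$, this is the analogue of Habegger's conjecture on weakly bounded height \cite{Ha}.

\begin{rmk}
From \cite{KSY,Ye} we take the notion of a standard extension; we do not use their theorems. The passage from Theorem~\ref{thm:height} to Theorem~\ref{thm:main} follows the plan of \cite{HP}. However, the Galois conjugates of a point may leave every fixed affinoid, so we cannot quote \cite{BK}. We prove a counting theorem that remains valid near the cusps. It uses the determinants of Bombieri and Pila \cite{BoP}, with degrees that grow with the height as in \cite{BN}.
\end{rmk}

Sections~\ref{sec:setup} and~\ref{sec:mono} fix the setting and determine the monodromy. Section~\ref{sec:st} contains the standard part argument, and Section~\ref{sec:charts} contains the analytic estimates. Both theorems are proved in Section~\ref{sec:proof}, and Section~\ref{sec:ex} gives examples.

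\section{Drinfeld modules over a curve}
\subsection{Special subvarieties}\label{sec:setup}
We refer to \cite{Goss} for the basic theory of Drinfeld modules and $t$-motives. We write $p$ for the characteristic, $\tau$ for the $q$-th power map, $\partial f$ for the constant term of a polynomial $f$ in $\tau$, and $\FF_\p=A/\p$. The norm $\|\cdot\|$ of a vector or polynomial is the largest absolute value of a coefficient. Let $\Omega_r\subseteq\PP^{r-1}(\C)$ be Drinfeld's period domain, so that $M_r(\C)=\GL_r(A)\backslash\Omega_r$.

\begin{Def}\label{def:special}
A \textbf{relation of shape $\{i,j\}$} on $\prod_i\Omega_{r_i}$ is a condition $z_i=ez_j$, where $r_i=r_j$, $e\in\GL_{r_i}(F)$, and $e$ is not scalar if $i=j$. We call $r_i$ its \textbf{rank}. A \textbf{special subvariety} is the image in $\prod_iM_{r_i}$ of an irreducible component of the locus defined by a set of relations.
\end{Def}

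Thus $(\varphi_1,\dots,\varphi_n)$ satisfies a relation of shape $\{i,j\}$ iff $\varphi_i,\varphi_j$ are isogenous (for $i\ne j$) or $\End(\varphi_i)\neq A$ (for $i=j$).

\begin{lem}\label{lem:shape}
A point on a special subvariety of codimension at least $2$ satisfies a relation of rank at least $3$, or two relations of rank $2$ with different shapes.
\end{lem}
\begin{proof}
Suppose that all its relations have rank $2$ and shape $\{i,j\}$. If $i=j$, they only involve one factor $\Omega_2$. If $i\neq j$, the matrix $e$ is unique up to a scalar, since otherwise there would be a relation of shape $\{i,i\}$. In both cases the codimension is at most $1$.
\end{proof}

\textbf{For the rest of the paper we fix a curve as in Theorem~\ref{thm:main}, and $Z$ denotes the normalization of a component of its preimage in the product of the fine moduli spaces of level $\theta$. Implied constants depend only on $Z$ unless stated otherwise.} So $Z$ is a smooth affine curve. It carries Drinfeld modules $\varphi_1,\dots,\varphi_n$ whose coefficients and $\theta$-torsion points lie in $\mathcal O(Z)$. Fix a finite morphism $\eta:Z\to\mathbb A^1$ and put $h(x)=h(\eta(x))$. Let $K$ be a finite extension of $F$ over which all this is defined, and let $L=\Fb(Z)$.

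We call $i$ \textbf{moving} if $Z\to M_{r_i}$ is not constant. The other $\varphi_i$ are taken with constant coefficients. Let $\Zt$ be a connected component of the Berkovich curve that parametrizes points of $Z$ together with bases $z_i\in\C^{r_i}$ of the period lattices. It is an \'etale Galois cover of $Z^{\mathrm{an}}$. Because of the level structure, its group $\Delta$ lies in $G(A)$, where $G=\prod_{i\text{ moving}}\SL_{r_i}$. The $z_i$ with $i$ not moving are constant. The others form a holomorphic map $z:\Zt\to\C^R$, $R=\sum_{i\text{ moving}}r_i$, with $z(\delta\xi)=\delta z(\xi)$ for $\delta\in\Delta$. The image of $\Delta$ in $G(\FF_\p)$ is the Galois group of the $\p$-torsion over $L$.

\subsection{Monodromy}\label{sec:mono}
Since $Z$ is Hodge generic, each $\varphi_i$ has endomorphism ring $A$ over $\overline L$. Hence the following applies.

\begin{fact}[{\cite{BP}}]\label{fact:BP}
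For $i$ moving, the closure of the image of $\Delta$ in $\SL_{r_i}(\widehat A)$ is open, and the image of the Galois group of $K(Z)$ in $\GL_{r_i}(\widehat A)$ is open.
\end{fact}

We pass to the product by the method of Serre and Ribet.

\begin{lem}\label{lem:product}
For almost all $\p$, the map $\Delta\to G(\FF_\p)$ is surjective.
\end{lem}
\begin{proof}
Suppose not. By Fact~\ref{fact:BP} and Goursat's lemma, there are moving $i\neq j$ with $r_i=r_j=r$ such that, for infinitely many $\p$, the image of $\Delta$ in $\mathrm{PSL}_r(\FF_\p)^2$ is the graph of an automorphism. This automorphism is composed of a conjugation by $\PGL_r(\FF_\p)$, a field automorphism and, only when $r\geq3$, possibly the inverse transpose. We may assume that the last occurs for all these $\p$ (put $\epsilon=-1$) or for none (put $\epsilon=1$). The Galois group of $K(Z)$ normalizes the graph, so its two images in $\PGL_r(\FF_\p)$ are related by the same automorphism.

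Take a model of $Z$ of finite type over $A$ over which the $\varphi_i$ extend. Let $y$ be a closed point of it, lying above $\p_y$. The Frobenius $\mathrm{Fr}_{i,y}$ of $\varphi_i$ at $y$ has a characteristic polynomial $X^r+a_1X^{r-1}+\dots+a_r\in A[X]$. Its roots all have the same absolute value, and $a_r$ generates $\p_y^{[k(y):\FF_{\p_y}]}$ \cite[\S4.12]{Goss}. Let $F_i\subseteq F$ be generated by the values $I(\mathrm{Fr}_{i,y})$, for all $y$ and all conjugation invariant regular functions $I$ on $\PGL_r$ over $\FF_p$.

We have $F_i=F$. Indeed, if $F_i\subseteq F^p$, then by Chebotarev's theorem $\tr^r/\det$ takes only $p$-th power values on an open subgroup of $\GL_r(F_\q)$, which is false. If $F/F_i$ is separable and nontrivial, then infinitely many primes $\q$ have residue degree greater than $1$ over $F_i$. But $\tr^r/\det$ generates $\FF_\q$ for almost all $\q$, by Fact~\ref{fact:BP}. Likewise $F_j=F$.

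Modulo each of our primes $\p\neq\p_y$, the value $I(\mathrm{Fr}_{j,y})$ is the image of $I(\mathrm{Fr}_{i,y}^\epsilon)$ under an automorphism of $\FF_\p$ that does not depend on $I$ or $y$. So the two families satisfy the same polynomial relations over $\FF_p$. This gives an automorphism $\alpha$ of $F$ with $\alpha(I(\mathrm{Fr}_{i,y}^\epsilon))=I(\mathrm{Fr}_{j,y})$.

The automorphism $\alpha$ has finite order, so it fixes a non-constant element of $F$. The value of this element generates $k(y)$ over $\FF_p$ for a set of $y$ of density one. Choose such a $y$, with $\p_y$ unramified over the fixed field, for which $\mathrm{Fr}_{j,y}$ has $a_{r-1}\neq0$. Then $0<|a_{r-1}|<|\p_y|$. So for $I=a_{r-1}^r/a_r^{r-1}$, the polar divisor of $I(\mathrm{Fr}_{j,y})$ is $(r-1)\p_y$. The polar divisor of $I(\mathrm{Fr}_{i,y}^\epsilon)$ is supported at $\p_y$. If $\epsilon=-1$ it is at most $\p_y$, as $I(g^{-1})=a_1^r/a_r$. Hence $\epsilon=1$ and $\alpha$ fixes $\p_y$. It acts trivially on $\FF_{\p_y}$, so $\alpha$ is the identity.

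Thus for every $y$ the eigenvalues of $\mathrm{Fr}_{i,y}$ and $\mathrm{Fr}_{j,y}$ differ by a common factor, whose $r$-th power lies in $\FF_q^\times$. Let $N=r(q-1)$. Then $g_i^N$ and $g_j^N$ have the same characteristic polynomial for all $(g_i,g_j)$ in the Zariski closure of the $\q$-adic Galois image. The $N$-th power map is surjective on maximal tori, so on the identity component the same holds for $g_i$ and $g_j$. The two absolutely irreducible representations are therefore isomorphic on an open subgroup. By the Tate conjecture over finitely generated fields \cite{Tag,Tam}, $\varphi_i$ and $\varphi_j$ are isogenous over $\overline L$. This contradicts Hodge genericity.
\end{proof}

The group $\Delta$ need not be finitely generated. To find short words in it, we use two results on finite groups.

\begin{fact}\label{fact:groups}
\begin{enumerate}
\item (\cite[Theorem 0.5]{LP}) There is a representation of $\PGL_r$ with the following property. If a finite subgroup of $\PGL_r(\overline{\FF}_p)$ has the same invariant subspaces as $\PGL_r$, then it lies between the fixed group of a Frobenius map and the derived subgroup of that group.
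\item (\cite{BGT,PySz}) A finite simple group $\Gamma$ of Lie type of bounded rank has diameter $(\log|\Gamma|)^{O(1)}$ with respect to every generating set.
\end{enumerate}
\end{fact}

\begin{lem}\label{lem:words}
There is a finite symmetric set $S\subseteq\Delta$ such that, for almost all $\p$, every element of $G(\FF_\p)$ is the reduction of a word in $S$ of length $(\log|\p|)^{O(1)}$.
\end{lem}
\begin{proof}
The tuples $(\tr\,\delta_i\cdot\tr\,\delta_i^{-1})_i$, for $\delta\in\Delta$, generate a subring of $\prod_iA$. It is finitely generated by the Artin--Tate lemma, and it maps onto $\prod_i\FF_\p$ for almost all $\p$ by Lemma~\ref{lem:product}. Choose $S$ so that its tuples generate this ring and $\langle S\rangle$ is Zariski dense in each $\SL_{r_i}$. The latter is possible: a Zariski closure of maximal dimension has normal identity component, and it is infinite since some trace is not constant.

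We now argue as in \cite{We}. By density, the reduction of $\langle S\rangle$ in $\PGL_{r_i}(\FF_\p)$ satisfies the hypothesis of Fact~\ref{fact:groups}(1) for almost all $\p$. Its adjoint traces generate $\FF_\p$, so it has order $\gg|\p|^{r_i^2-1}$, and it equals $\mathrm{PSL}_{r_i}(\FF_\p)$. The trace ring excludes graphs of automorphisms, so $S$ generates $G(\FF_\p)$. Finally, by Schreier's lemma, the largest diameter of a group extension is at most four times the product of the largest diameters of its kernel and quotient. Apply Fact~\ref{fact:groups}(2) along a composition series.
\end{proof}

\subsection{Standard parts of Frobenius translates}\label{sec:st}
In this section we write $k=\Fb$ and regard it as the constant field of $L$. Let $h_L$ be the geometric height on projective spaces over $\overline L$, normalized by $h_L(\eta)=1$. The height of a subspace is that of its Pl\"ucker point. We have $h_L\geq 0$ and $h_L(V+V')\leq h_L(V)+h_L(V')$, and $h_L(V)=0$ iff $V$ is defined over $k$.

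Let $t$ be a variable and $\Psi\in\GL_N(L[t,(t-\theta)^{-1}])$. For a constant $b$ put
\[
\sigma_b(v)=\Psi(b^q)\,v^{(q)},\qquad \sigma_b^m=\sigma_{b^{q^{m-1}}}\circ\dots\circ\sigma_{b^q}\circ\sigma_b,
\]
where $v^{(q)}$ is obtained by raising the coordinates to the $q$-th power. For $b=\theta$ and for $b\in\overline{\FF}_q$, these are semilinear bijections of $\overline L{}^N$.

Let $a\in\overline{\FF}_q$ have degree $d$ over $\FF_q$. By Lang's theorem, the vectors fixed by $\sigma_a^d$ form an $\FF_{q^d}$-structure on $(L^{\mathrm{sep}})^N$.

\begin{Def}
We say that $\Psi$ is \textbf{irreducible} if, for some such $a$, the Galois group of $L$ acts absolutely irreducibly on the fixed vectors.
\end{Def}

Let $k^*$ be a field extension of $k$, and let $\mathcal R\supseteq k$ be a valuation ring of $k^*$ with residue field $k$. This is the trivially valued case of a standard extension in the sense of \cite{Ye}, and it is the setting of \cite{KSY}. The residue map $\st:\mathcal R\to k$ extends to a ring homomorphism $\st:\mathcal R\otimes_kL\to L$. A nonzero vector over $k^*\otimes_kL$ has a $k^*$-multiple whose standard part is defined and nonzero.

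\begin{prop}\label{prop:st}
Let $\Psi$ be irreducible, and let $V$ be a nonzero proper subspace of $\overline L{}^N$ that is defined over a purely inseparable extension of $L$. Then $h_L(\sigma_\theta^mV)$ is unbounded in $m$.
\end{prop}
\begin{proof}
Assume that it is bounded. For large $m$, the translate $\sigma^m_\theta V$ is defined over $L$. By Riemann--Roch, it has a Pl\"ucker vector $w_m$ with entries in a finite dimensional $k$-subspace of $L$ that does not depend on $m$.

Let $k^*$ be a nonprincipal ultrapower of $k$, and let $b\in k^*$ be the class of $(\theta^{q^m})_m$. For each $l\geq0$, the sequence $(w_{m+l})_m$ defines a nonzero Pl\"ucker vector $w_l^*$ over $k^*\otimes_kL$. Moreover,
\begin{equation}\label{eq:prop}
w^*_{l+1}\ \text{ is proportional to }\ \big(\textstyle\bigwedge^{\dim V}\Psi(b^{q^{l+1}})\big)\,(w_l^*)^{(q)}.
\end{equation}
Let $a$, of degree $d$, witness irreducibility. Since $b$ is transcendental over the algebraically closed field $k$, there is a valuation ring $\mathcal R$ as above with $\st(b)=a$. Scale each $w_l^*$ so that its standard part is nonzero, and let $W\subseteq L^N$ have Pl\"ucker vector $\st(w_0^*)$. As $\theta\notin\overline{\FF}_q$, the matrices in (\ref{eq:prop}) have invertible standard parts. So $\sigma_a^lW$ has Pl\"ucker vector $\st(w_l^*)$, and $h_L(\sigma^l_aW)$ is bounded in $l$.

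Let $B$ be a matrix whose columns are a basis of fixed vectors of $\sigma_a^d$, and write $W\otimes L^{\mathrm{sep}}=BW_0$. Then $\sigma_a^{dl}W=BW_0^{(q^{dl})}$ has height $q^{dl}h_L(W_0)+O(1)$. Hence $h_L(W_0)=0$, and $W_0$ is defined over $k$. Since $W$ is defined over $L$, the Galois group of $L$ stabilizes $W_0$ in its representation on the fixed vectors. This contradicts irreducibility.
\end{proof}

\begin{cor}\label{cor:grow}
Let $\Psi$ be irreducible and let $0\neq Q\subsetneq L^N$ be a subspace. Then
\[
\mu_m=\inf\{h_L(\sigma_\theta^mv):0\neq v\in Q\otimes\overline L\}
\]
tends to infinity with $m$.
\end{cor}
\begin{proof}
There is $c$ such that $|h_L(\sigma_bV)-qh_L(V)|\leq c$ for all subspaces $V$ and all $b\in k$ with $b^q\neq\theta$, because $b$ is a constant. Tate's limit $\hat h(V)=\lim q^{-m}h_L(\sigma_\theta^mV)$ therefore exists, and $|h_L(\sigma^m_\theta V)-q^m\hat h(V)|\leq c$. It is subadditive and invariant under $\mathrm{Aut}(\overline L/L)$. It suffices to bound $\hat h$ away from $0$ on the lines in $Q\otimes\overline L$.

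If this fails, let $s$ be the largest dimension in which $Q\otimes\overline L$ has subspaces with $\hat h$ arbitrarily small. Choose $\varepsilon>0$ such that $\hat h\geq2\varepsilon$ on its subspaces of larger dimension. By subadditivity, exactly one $s$-dimensional subspace $V$ has $\hat h(V)<\varepsilon$. Then $\hat h(V)=0$, and $V$ is invariant under $\mathrm{Aut}(\overline L/L)$. This contradicts Proposition~\ref{prop:st}.
\end{proof}

For almost all $x\in Z(\Fb)$, the subspace $\sigma^m_\theta Q$ specializes to the subspace $\sigma_\theta^mQ_x$ of $\Fb{}^N$ computed from the specializations of $\Psi$ and $Q$.

\begin{cor}\label{cor:ineq}
Let $\Psi$ and $Q$ be as above, and let $C>0$. There are $m$ and $C'$ such that $h(v)\geq Ch(x)-C'$ for almost all $x\in Z(\Fb)$ and all nonzero $v\in\sigma_\theta^mQ_x$.
\end{cor}
\begin{proof}
Let $\overline Z$ be the smooth completion of $Z$. The subspace $\sigma_\theta^mQ$ defines a projective subbundle of $\overline Z\times\PP^{N-1}$. Let $D$ be the pullback to it of the polar divisor of $\eta$. By the definition of $\mu_m$, the class $\mathcal O(1)-\mu_mD$ is nonnegative on every curve in this bundle. Adding the ample class $\mathcal O(1)+D$, we find that $\mathcal O(2)-(\mu_m-1)D$ is ample. So $2h(v)-(\mu_m-1)h(x)$ is bounded below. Now choose $m$ with $\mu_m\geq2C+1$.
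\end{proof}

\subsection{Charts and a zero estimate}\label{sec:charts}
For $T\geq3$, we write $X\preccurlyeq T$ if $X\leq\exp((\log T)^C)$, with $C$ depending only on $Z$. Such bounds are preserved by products and by composition, and they imply $X=o(e^{cT})$ for every $c>0$.

The following is a consequence of the Poisson--Jensen formula and the positivity of Green functions.

\begin{fact}[{see \cite{Th}}]\label{fact:pot}
A compact set $X\subseteq\Zt$ lies in a connected component of the interior of some affinoid $X^+\subseteq\Zt$. Fix type 2 points $\xi,\xi'\in X$ and a classical point $u\in X$. There are $C$ and $\kappa<1$ such that every holomorphic $f\neq0$ on $X^+$ with $|f|\leq1$ satisfies the following.
\begin{enumerate}
\item Both $-\log|f(\xi')|$ and the number of zeros of $f$ in $X$ are at most $-C\log|f(\xi)|$.
\item If $f$ vanishes to order $m$ at $u$, then $|f|\leq\kappa^m$ on $X$.
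\end{enumerate}
\end{fact}

Zeros are always counted with multiplicity.

\begin{lem}\label{lem:lower}
Fix a type 2 point $\xi\in\Zt$. If $P$ is a polynomial on $\C^R$ of degree at most $d$, where $d\geq3$, and $\|P\|=1$, then $-\log|P(z(\xi))|\preccurlyeq d$.
\end{lem}
\begin{proof}
A product of elementary matrices gives a dominant polynomial map from an affine space to $G$. So if $|\p|$ exceeds a fixed multiple of $d$, no nonzero function of degree at most $d$ on $G$ vanishes on $G(\FF_\p)$. Choose such a $\p$ with $|\p|\ll d$, and a basis of these functions consisting of monomials. The basis has $d^{O(1)}$ elements.

By Lemma~\ref{lem:words}, there are words $\delta_\nu$ of length at most $l=(\log d)^{O(1)}$ at which the values of the basis form a square matrix that is invertible modulo $\p$. Its entries lie in $A$ and have absolute value at most $e^{O(ld)}$, and its determinant has absolute value at least $1$. By Cramer's rule, the coefficients of the function $g\mapsto P(gz(\xi))$ are at most $\exp(d^{O(1)})\max_\nu|P(z(\delta_\nu\xi))|$. On the other hand, one of these coefficients is at least $e^{-O(d)}$, because the integral points of $G$ act transitively on the tuples of vectors with given norms. So $-\log|P(z(\delta_\nu\xi))|\leq d^{O(1)}$ for some $\nu$.

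Let $X=\{\xi\}\cup S\xi$. There is $B=e^{O(ld)}$ with $|P(z)|\leq B$ on $\delta X^+$ for all words $\delta$ of length at most $l$. Put $v(\delta)=\log B-\log|P(z(\delta\xi))|$. Fact~\ref{fact:pot}(1) gives $v(\delta)\leq Cv(\delta s)$ for $s\in S$. Hence $v(1)\leq C^lv(\delta_\nu)\preccurlyeq d$.
\end{proof}

Next we control the periods near a cusp, that is, a point of $\overline Z\setminus Z$. The proof is a convergent form of the Tate uniformization in \cite[\S7]{Dr}.

\begin{lem}\label{lem:cusp}
Let $\varphi$ be one of the $\varphi_i$. Near a cusp, conjugate it by a meromorphic function so that it has stable reduction, and let $\Lambda_s$ be its lattice. Every sufficiently small closed disc around the cusp, identified with $|s|\leq1$, has the following property. The nonzero vectors of $\Lambda_s$ are bounded away from $0$. For small $\rho$, the annulus $\rho\leq|s|\leq1$ has a finite \'etale cover of degree $(\log\rho^{-1})^{O(1)}$ on which $\Lambda_s$ has a holomorphic basis of size $O(\log\rho^{-1})$.
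\end{lem}
\begin{proof}
Stable reduction is achieved by scaling the smallest nonzero $\theta$-torsion point to $1$. Then the coefficients are holomorphic at $s=0$, where they define a Drinfeld module of rank $r'$ with $1\leq r'\leq r$. We shrink the disc freely, rescaling $s$ each time. The exponential $\exp_s$ is entire, uniformly in $s$.

Choose an orthogonal basis of $\Lambda_0$ and a disc containing it. After shrinking, the zeros of $\exp_s$ in that disc are holomorphic in $s$ and close to their values at $0$. This gives the first assertion. The deformed basis spans a sublattice $\Lambda_s'\subseteq\Lambda_s$ isometric to $\Lambda_0$. Let $\psi$ be its Drinfeld module and $\varepsilon_s$ its exponential. The Newton polygons of $\psi_\theta$ and $\varepsilon_s$ do not depend on $s$. Write
\[
\exp_s=u_s\circ\varepsilon_s,\qquad u_s(X)=\sum_m c_m(s)X^{q^m}.
\]
The $c_m$ are holomorphic and $u_s$ is entire uniformly in $s$. Also $u_0(X)=X$ and $u_s\psi_\theta=\varphi_\theta u_s$.

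\begin{claim*}
$q^{-m}\,\mathrm{ord}_{s=0}(c_m)\to\infty$.
\end{claim*}
\begin{proof}[Proof of claim]
Let $N_s(Y)$ be the supremum of $|u_s|$ on $|X|\leq Y$. Conjugating by a constant and shrinking, we find $Y_0>1$ with $N_s(Y_0)=Y_0$ and
\[
N_s\big(Y^{q^{r'}}\big)\leq\max\big(N_s(Y)^{q^{r'}},\ |s|\,N_s(Y)^{q^r}\big)\qquad(Y\geq Y_0).
\]
This follows from the functional equation, since $\psi_\theta$ maps the disc of radius $Y$ onto that of radius $Y^{q^{r'}}$. For small $s$, iterating from $Y_0$ gives $N_s(Y)=Y$ for some $Y$ between $|s|^{-1/q^r}$ and $|s|^{-1}$. Given $a>0$, the number of further steps needed to pass $|s|^{-a}$ is bounded in terms of $a$. So $N_s(|s|^{-a})\leq|s|^{-C_a}$, and $\mathrm{ord}(c_m)\geq aq^m-C_a$ for all $m$.
\end{proof}

By the claim, there are arbitrarily large $a$ for which $\mathrm{ord}(c_m)-aq^m$ attains its minimum at a single $m$. Fix one. By the Schwarz lemma, after shrinking, that term dominates $u_s$ on $|X|=|s|^{-a}$. So $u_s$ has no zeros on this circle and a constant number inside it.

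Since $\log|\varepsilon_s|$ grows at least linearly with the radius, there is $Y\ll\log\rho^{-1}$ with $|\varepsilon_s|>\rho^{-a}$ on $|X|=Y$. Over the annulus, the set
\[
\Sigma_s=\{\lambda\in\Lambda_s:|\lambda|<Y,\ |\varepsilon_s(\lambda)|<|s|^{-a}\}
\]
is unchanged if the inequalities are made non-strict, so it is locally constant. It has $O(Y^r)$ elements and contains a basis of $\Lambda'_s$.

The $\theta$-torsion points of $\varphi$ have size at most $|s|^{-O(1)}$, and $u_s$ maps each disc around $0$ onto a disc containing it. So they are of the form $u_s(X)$ with $|X|\leq|s|^{-O(1)}$. Write $X=\varepsilon_s(\lambda/\theta)$ with $\lambda\in\Lambda_s$. If $a$ was taken large enough, then $|\varepsilon_s(\lambda)|=|\psi_\theta(X)|<|s|^{-a}$. Thus $\Sigma_s+\Lambda'_s$ maps onto $\Lambda_s/\theta\Lambda_s$, and $\Sigma_s$ contains $r$ independent vectors. They become single valued on a cover of degree at most $(\#\Sigma_s)^r$. Finally, $\Lambda_s$ has a basis whose coordinates with respect to these vectors have absolute value at most $1$.
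\end{proof}

A polynomial on $\C^R$ is \textbf{multihomogeneous} if it is homogeneous in each moving $z_i$.

\begin{prop}\label{prop:charts}
There is $\kappa<1$ such that, for $T\geq3$, the set $\{x\in Z(\C):\log|\eta(x)|\leq T\}$ is covered by the images of $O(1)$ sets $U^\circ\subseteq U(\C)$. Here each $U$ is a smooth affinoid curve, \'etale over $Z$, with the following properties.
\begin{enumerate}
\item After conjugating the moving $\varphi_i$ by units, the period lattices have holomorphic bases $z_i$ on $U$. There is $Y\preccurlyeq T$ with $Y^{-1}\|\ell\|\leq|\ell\cdot z_i|\leq Y\|\ell\|$ for all $\ell\in F^{r_i}$.
\item There is an effective divisor $E$ on $U$ with $\deg E\preccurlyeq T$ such that, if $f$ is holomorphic and $\mathrm{div}f\geq mE$, then $|f|\leq\kappa^m\sup_U|f|$ on $U^\circ$.
\item Let $P$ be multihomogeneous of degree at most $d$ with $\|P\|=1$. Then $P(z)$ has $\preccurlyeq d+T$ zeros on $U$, and $-\log|P(z)|\preccurlyeq d+T$ on the Shilov boundary of $U$.
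\end{enumerate}
\end{prop}
\begin{proof}
Remove a small fixed open disc around each cusp. What remains is covered by the image of a compact set $X\subseteq\Zt$. Take $U=X^+$ and $U^\circ=X(\C)$. Then (1) holds by compactness, and (2) is Fact~\ref{fact:pot}(2). Property (3) follows from Lemma~\ref{lem:lower} and Fact~\ref{fact:pot}(1), applied to the compact set $U$.

At a cusp, take $\rho=q^{-m}$ with $m$ a large multiple of $\lceil T\rceil$. Lemma~\ref{lem:cusp}, applied to each moving $\varphi_i$, gives a cover of degree $T^{O(1)}$ of the annulus $\rho\leq|s|\leq1$. Let $U$ and $U^\circ$ be its parts above $q\rho\leq|s|\leq q^{-1}$ and $q^2\rho\leq|s|\leq q^{-2}$. Our bases differ from orthogonal ones by matrices in $\GL_{r_i}(A)$ of norm $O(T)$, which gives (1). For (2), let $E$ be the divisor of zeros of $\theta s+\theta^{1-m}/s$. This function has absolute value $1$ on the Shilov boundary and at most $1/q$ on $U^\circ$.

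For (3), scale $P(z)$ by a constant of size $T^{-O(d)}$ to get a function $f$ with $|f|\leq1$. Let $\nu(y)$ be the logarithm of the absolute value of the norm of $f$ at the Gauss point $|s|=q^y$. It is a convex function on $[-m,0]$ with $\nu\leq0$. At each point above the Gauss point $|s|=q^{-1}$, the tuple $z$ is, up to a fixed rescaling of the $z_i$, of the form $\gamma z(\xi)$. Here $\xi\in\Zt$ is fixed, and $\gamma\in\prod\GL_{r_i}(A)$ has $\|\gamma^{\pm1}\|\leq T^{O(1)}$. Lemma~\ref{lem:lower}, applied to the polynomials $P\circ\gamma$, gives $-\nu(-1)\preccurlyeq d+T$.

By convexity, $\nu\geq m\nu(-1)$ on $[1-m,-1]$, and the one-sided slopes of $\nu$ there are at most $m|\nu(-1)|$ in absolute value. The first bound controls $f$ on the Shilov boundary, because $|f|\leq1$ on all sheets. The second bounds the number of zeros.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}
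\subsection{The height bound}
Let $\varphi_\theta=\theta+g_1\tau+\dots+g_r\tau^r$ be a Drinfeld module over a field $K'$. Its $t$-motive is $K'\{\tau\}$, with $t$ acting by right multiplication by $\varphi_\theta$. It is free over $K'[t]$ with basis $1,\tau,\dots,\tau^{r-1}$. In coordinates, left multiplication by $\tau$ is $v\mapsto\Phi v^{(1)}$, where the twist raises the coefficients in $K'$ to the $q$-th power. The matrix $\Phi$ is a companion matrix of determinant $\pm(t-\theta)/g_r$. The map $\partial$ is the first coordinate $\ell$, evaluated at $t=\theta$.

An isogeny $f:\varphi_i\to\varphi_j$ acts by right multiplication, through a matrix $E_f(t)$. We have
\begin{equation}\label{eq:E}
E_f\Phi_j=\Phi_iE_f^{(1)},\qquad \deg_tE_f\leq\deg_\tau f,\qquad\ell E_f(\theta)=\partial f\cdot\ell.
\end{equation}
Composing $f$ with a dual isogeny gives a nonzero element of $\FF_q[t]$, so $E_f(\theta)$ is invertible.

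If $i=j$ and $f\notin A$, then $E_f(\theta)$ is not scalar, even when $F(f)/F$ is inseparable. Indeed, the characteristic polynomial of $E_f$ is $P^{r'}$, with $P\in\FF_q[t,X]$ irreducible and $r'<r$. The point $(\theta,\partial f)$ is a generic point of the curve $P=0$, hence smooth. But if $E_f(\theta)$ were scalar, the characteristic polynomial would vanish there to order at least $r$.

\begin{proof}[Proof of Theorem~\ref{thm:height}]
At each place of a field of definition of $x$ and $f$, the Gauss norms satisfy $\|E_f\|^q\leq\|\Phi_i^{-1}\|\,\|E_f\|\,\|\Phi_j\|$ by (\ref{eq:E}). Summing over the places, we see that the coefficients of $E_f$ have affine height $O(h(x)+1)$. Hence, for affine heights,
\begin{equation}\label{eq:upper}
h\big(E_f(\theta^{q^m})\big)\leq C_0(h(x)+1)+q^m\deg_\tau f,
\end{equation}
where $C_0$ \emph{does not depend on $m$}. As $Z$ is Hodge generic, $i$ or $j$ is moving. Replacing $f$ by a dual isogeny, we may assume that $i$ is. We now choose $\Psi$, $Q$ and nonzero vectors $v_m\in\sigma_\theta^mQ_x$.

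If $i=j$, take $\Psi=\Phi_i$ and $Q=\ker\ell$. The matrix $E_f(\theta)-\partial f$ is nonzero and has image in $Q_x$. By (\ref{eq:E}), the map $\sigma^m_\theta$ conjugates it to $E_f(\theta^{q^m})-(\partial f)^{q^m}$. Let $v_m$ be a nonzero column of the latter. Note that $(\partial f)^{q^m}$ is an eigenvalue of $E_f(\theta^{q^m})$, so it is bounded by that matrix at every place.

If $j$ is not moving, take the same $\Psi$ and $Q$, and fix $0\neq u\in\ker\ell$ with coordinates in $\FF_q$. Let $v_m=\sigma_\theta^m(E_f(\theta)u)$. By (\ref{eq:E}), $v_m=E_f(\theta^{q^m})u_m$, where $u_m$ does not depend on $x$ or $f$.

If $j\neq i$ is moving, let $\Psi$ act on square matrices by $X\mapsto\Phi_iX\Phi_j^{-1}$, and let $Q=\{X:\ell X\in L\ell\}$. Then $E_f(\theta)\in Q_x$. Let $v_m=\sigma_\theta^m(E_f(\theta))=E_f(\theta^{q^m})$.

When $a$ is a root of $\p$, the fixed vectors for $\Phi_i$ form the dual of $\varphi_i[\p]$. So $\Psi$ is irreducible in all three cases, by Lemma~\ref{lem:product}. In all three cases, $h(v_m)$ is bounded by the right side of (\ref{eq:upper}) plus a constant depending on $m$. Apply Corollary~\ref{cor:ineq} with $C=C_0+1$. This fixes $m$ and gives $h(x)\leq q^m\deg_\tau f+O(1)$.
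\end{proof}

\subsection{Counting}
Let $\mathcal I\subseteq\C^N\times\C^R$ be a Zariski closed set that is invariant under scaling the first factor and under scaling each $z_i$. Call $w\in\C^N$ \textbf{admissible} if the fibre $\mathcal I_w\subseteq\C^R$ has codimension at least $2$. The fibres are cones, so this is an open condition. In this section, constants may also depend on $\mathcal I$.

\begin{prop}\label{prop:count}
Let $U^\circ$ be as in Proposition~\ref{prop:charts}. There are $\preccurlyeq T$ points $u\in U^\circ$ such that $z(u)\in\mathcal I_w$ for some nonzero admissible $w\in A^N$ with $\log\|w\|\leq T$.
\end{prop}
\begin{proof}
We prove the following by induction on $m$. If $V\subseteq\C^N$ is an irreducible cone of dimension $m$ and degree $D$, then there are $\preccurlyeq D+T$ such points $u$ with $w\in V$.

Let $J$ be the closure of the part of $\mathcal I$ lying above the nonzero admissible points of $V$. It has dimension at most $m+R-2$, and degree $O(D)$ by B\'ezout's theorem. If $m\leq2$, then its projection to $\C^R$ is not dense, because $J$ is a cone in $w$. So a nonzero multihomogeneous polynomial of degree $O(D)$ vanishes at all our $z(u)$, and Proposition~\ref{prop:charts}(3) applies.

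Let $m\geq3$. Choose $m$ of the coordinates, $y=(y_1,\dots,y_m)$, that are algebraically independent on $V$. The projection of $J$ to the $(y,z)$-space has codimension at least $2$. So, after a change of the variables $y$ by a norm preserving matrix, $J$ satisfies two equations
\[
P_1(y_1,\dots,y_m,z)=0,\qquad P_2(y_1,\dots,y_{m-1},z)=0
\]
of norm $1$ and degree $O(D)$ with the following properties. They are multihomogeneous in $z$ and homogeneous in $y$, of degrees $D_1$ and $D_2$. The coefficients $Q_1(z)$ of $y_m^{D_1}$ in $P_1$ and $Q_2(z)$ of $y_{m-1}^{D_2}$ in $P_2$ have norm $1$. Indeed, since the residue field of $\C$ is infinite, we can arrange this first for $P_1$ and then, changing only $y_1,\dots,y_{m-1}$, for $P_2$. Put $Q=Q_1Q_2$. By Proposition~\ref{prop:charts}(3), we may discard the points with $Q(z(u))=0$.

Let $\mathcal P$ be the space of forms of degree $d$ in $y$, and let $M=\dim\mathcal P\gg d^{m-1}$. For $H\in\mathcal P$ with $\|H\|\leq1$, division by $P_1$ and then by $P_2$ gives
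\[
Q(z)^dH(y)=\sum_\beta c_\beta(z)y^\beta\quad\text{on }J.
\]
Here $\beta$ runs over the $O(D^2d^{m-3})$ exponents of degree $d$ with $\beta_m<D_1$ and $\beta_{m-1}<D_2$. The polynomials $c_\beta$ depend linearly on $H$, and have norm at most $1$ and degree $O(Dd)$.

Let $\mathcal P_0\subseteq\mathcal P$ be the subspace on which
\[
\mathrm{div}\,c_\beta(z)\geq d\,\mathrm{div}\,Q(z)+dlE\quad\text{on $U$, for all $\beta$}.
\]
For $H\in\mathcal P_0$ with $\|H\|\leq1$, the functions $c_\beta(z)/Q(z)^d$ are holomorphic on $U$. By the maximum principle and Proposition~\ref{prop:charts}, they are at most $(\kappa^le^{B})^d$ on $U^\circ$, for some $B\preccurlyeq D+T$. So we can choose $l\preccurlyeq D+T$, independent of $d$, such that $|H(y(w))|<e^{-dT}$ at all our points. The codimension of $\mathcal P_0$ is at most $B'd^{m-2}$, for some $B'\preccurlyeq D+T$. Hence we can choose $d\preccurlyeq D+T$ with $\dim\mathcal P_0\geq M/2$.

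Evaluate the monomials of degree $d$ in the original coordinates $y$ at any $M$ of our vectors $w$. The determinant lies in $A$. Its absolute value does not change if we replace the monomials by an orthonormal basis of $\mathcal P$ that extends one of $\mathcal P_0$. Then at least half of the columns have norm less than $e^{-dT}$, and the others have norm at most $e^{dT}$. So the determinant has absolute value less than $1$, and it vanishes.

Thus one nonzero form in $\mathcal P$ vanishes at all our $w$. It does not vanish on $V$. It cuts out at most $dD$ irreducible cones of dimension $m-1$ and degree at most $dD$, and the induction hypothesis applies to them.
\end{proof}

\subsection{Galois orbits}
We need two more results. In the first, the height of a Drinfeld module is that of its coefficients.

\begin{fact}[{\cite{DD}}]\label{fact:DD}
Let $\varphi,\psi$ be Drinfeld $A$-modules of rank $r$ over a finite extension $K'$ of $F$. If they are isogenous over $\Fb$, then there is an isogeny between them of degree at most $([K':F](h(\varphi)+2))^{c}$, where $c$ depends only on $q$ and $r$.
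\end{fact}

\begin{fact}\label{fact:pic}
Let $F'/F$ be a finite extension of genus $g$ with one place above $\infty$, and let $A'$ be the integral closure of $A$ in $F'$.
\begin{enumerate}
\item (\cite{Dr}, see also \cite{Hu}) The moduli space of Drinfeld $A'$-modules of a given rank is irreducible over $F'$ and has $\#\Pic(A')$ geometric components. So each of its points has degree at least $\#\Pic(A')$ over $F'$.
\item (\cite[Proposition 3.1]{Br1}) We have $g\ll1+\log\#\Pic(A')$.
\end{enumerate}
\end{fact}

\begin{lem}\label{lem:small}
Suppose that $x\in Z(\Fb)$ satisfies a relation of shape $\{i,j\}$. Then there is an isogeny $f:\varphi_i\to\varphi_j$ at $x$, with $f\notin A$ if $i=j$, such that
\[
\deg_\tau f\ll\log[K(x):K]+\log(h(x)+2).
\]
\end{lem}
\begin{proof}
For $i\neq j$ this is Fact~\ref{fact:DD}. Let $i=j$, and embed $F'=\End(\varphi_i)\otimes F$ in $\Fb$ by $\partial$. All endomorphisms are defined over $K'=K(x)F'$, and $[K':K(x)]\leq r_i$. By \cite[Proposition 4.7.19]{Goss}, $\varphi_i$ is isogenous to a Drinfeld $A'$-module $\psi$ defined over $K'$. Fact~\ref{fact:pic} gives $g\ll1+\log[K':F]$. By Riemann--Roch, there is $b\in A'\setminus A$ with $\deg_\tau\psi_b\ll g+1$. Let $f_0:\varphi_i\to\psi$ be given by Fact~\ref{fact:DD}, and let $f_1$ be a dual isogeny. Take $f=f_1\psi_bf_0$.
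\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $x\in Z$ lie above a special subvariety of codimension at least $2$. That subvariety is defined over $\Fb$ and does not contain the curve, so $x\in Z(\Fb)$. Take the one or two shapes given by Lemma~\ref{lem:shape}, and for each an isogeny as in Lemma~\ref{lem:small}. Let $\delta\geq3$ be the least integer that bounds their $\tau$-degrees. Isogenies of bounded degree define a constructible subset of $Z$ that misses the generic point, hence a finite set. So it suffices to bound $\delta$. By Theorem~\ref{thm:height} and Lemma~\ref{lem:small}, there is $c>0$ with
\begin{equation}\label{eq:LGO}
h(x)\ll\delta,\qquad[K(x):K]\gg e^{c\delta}.
\end{equation}

The conjugates $x'$ of $x$ over $K$ carry isogenies of the same shapes and degrees. By the height bound, at least half of them satisfy $\log|\eta(x')|\ll\delta$. Apply Proposition~\ref{prop:charts} with $T\ll\delta$, and lift each such $x'$ to a point $u$ of one of the sets $U^\circ$. An isogeny $f:\varphi_i\to\varphi_j$ at $x'$ gives
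\[
\partial f\cdot z_i(u)=e\,z_j(u),
\]
where $e$ is a matrix over $A$ with $|\det e|=\deg f$, which is not scalar if $i=j$. By Proposition~\ref{prop:charts}(1), $\|e\|\,\|e^{-1}\|\leq Y^4$. Hence $\log\|e\|\leq\delta\log q+4\log Y$, which is at most $T$ if $T$ is a suitable multiple of $\delta$.

Let $w$ be the tuple of entries of these one or two matrices. Let $\mathcal I$ be defined by the corresponding equations $z_i\wedge ez_j=0$, with the constant vectors substituted for the $z_i$ that are not moving. Only finitely many sets $\mathcal I$ occur.

\begin{claim*}
$w$ is admissible.
\end{claim*}
\begin{proof}[Proof of claim]
Each shape contains a moving index. Suppose first that the rank $r$ is at least $3$. If $i\neq j$, the fibre has codimension $r-1$. If $i=j$, then $F[e]$ is a field different from $F$, so the eigenspaces of $e$ have dimension at most $r/2$, and hence at most $r-2$.

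In rank $2$, the fibre is defined by two polynomials. Each irreducible factor of either one involves exactly the moving indices of its shape. A common factor would force the shapes to be $\{i,l\}$ and $\{j,l\}$, or $\{i,l\}$ and $\{l,l\}$, with $i$ and $j$ not moving. Then a relation of shape $\{i,j\}$ or $\{i,i\}$ would hold on all of $Z$, which is excluded.
\end{proof}

By Proposition~\ref{prop:count}, the number of conjugates of $x$ is $\preccurlyeq\delta$. It remains to bound the inseparable degree $p^m$ of $K(x)/K$.

Let $s$ be a local parameter at one of the points $u$. After base change to $\C$, the closed point $x$ of $Z$ has multiplicity $p^m$ at $x'$. So $\C[s]/(s^{p^m})$ is an algebra over $K(x)$, and over $K(x)^{\mathrm{sep}}$ by Hensel's lemma. Isogenies in generic characteristic are defined over the separable closure, so $f$ extends to this ring. There we still have $f\circ\exp_i=\exp_j\circ\,\partial f$. Since $\exp_j$ has derivative $1$, its zeros lift uniquely, and therefore $\partial f\cdot z_i=ez_j$ modulo $s^{p^m}$. Some coordinate of $z_i\wedge ez_j$ is a nonzero multihomogeneous polynomial of degree at most $2$ in $z$, and it vanishes to order at least $p^m$ at $u$. By Proposition~\ref{prop:charts}(3), $p^m\preccurlyeq\delta$.

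Thus $[K(x):K]\preccurlyeq\delta$. Together with (\ref{eq:LGO}), this bounds $\delta$.
\end{proof}

\section{Examples}\label{sec:ex}
We illustrate Theorem~\ref{thm:main} with one curve in a single factor and one in a product.

\begin{eg}
Let $r\geq3$ and $\varphi_\theta=\theta+x\tau+\tau^r$. At $x=\infty$, the stable reduction has rank $1$. The degree of the generic endomorphism field divides this rank, so the curve is Hodge generic. Hence $\End(\varphi)=A$ for all but finitely many $x\in\C$. For prime $r$ this follows from Fact~\ref{fact:breuer}. For composite $r$ it also rules out endomorphism fields of intermediate degree, which correspond to special subvarieties of positive dimension.
\end{eg}

\begin{eg}
Consider the curve $(x,\,1/x,\,1-x)$ in $M_2^3$. Its coordinates have the same degree, and it does not pass through $(\infty,\infty,\infty)$. So it satisfies the analogue of neither the hypothesis of \cite{HP} nor that of \cite{DO}. It is Hodge generic, because the diagonal is the only modular curve of degree $1$ over the $j$-line. Hence there are only finitely many $x$ for which the three Drinfeld modules with these $j$-invariants are isogenous.
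\end{eg}

Our proofs use that $Z$ is a curve, that it is defined over $\Fb$, and that $A$ is a polynomial ring.

\begin{question}
Does Theorem~\ref{thm:main} hold for curves over $\C$ and for arbitrary coefficient rings? For a subvariety of higher dimension, does Theorem~\ref{thm:height} hold for the isolated points of its unlikely intersections?
\end{question}

\end{document}
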